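\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\J{\mathcal J}
\newcommand\hil{\mathcal H}
\newcommand\hilk{\mathcal K}
\newcommand\hill{\mathcal L}
\newcommand\ftwo{\mathbb F_2}
\newcommand\fn{\mathbb F_n}
\newcommand\cstar{{\rm C}^*}
\newcommand\cred{{\rm C}^*_{\rm r}}
\newcommand\cp{{\rm C}^*_{\ell^p}}
\newcommand\omin{\otimes_{\rm min}}
\newcommand\omax{\otimes_{\rm max}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[The reduced free group C$^*$-algebra detects nuclearity]{The Reduced
C$^*$-Algebra of a Free Group Detects Nuclearity, and a Reduced Analogue of
Ando's Theorem}
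\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farenick, Kavruk, and Paulsen proved that a multivariable form of Ando's
theorem, stated in terms of the full C$^*$-algebra of a free group, holds in a
C$^*$-algebra exactly when that algebra has the weak expectation property. We
show that the reduced C$^*$-algebra tests for nuclearity instead: $\A$ is nuclear
if and only if $\A\omin\cred(\ftwo)=\A\omax\cred(\ftwo)$. For every non-nuclear
$\A$ there are at least continuum many C$^*$-norms on this tensor product, and the
identity map of $\cstar(\ftwo)$ factors approximately through the unitised kernel
of the quotient map from the maximal to the minimal tensor product. Thus every
non-nuclear C$^*$-algebra yields a counterexample to the QWEP conjecture. We also
prove that a von Neumann algebra is injective if and only if all of its
correspondences with the free group factor are weakly coarse. This is a positive
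form of von Neumann's problem, valid for all von Neumann algebras.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $g_1,g_2$ be the generators of the free group $\ftwo$, and let $x_1,x_2$ be
elements of a unital C$^*$-algebra $\A$. The \emph{free joint numerical radius}
$w(x_1,x_2)$ of Farenick, Kavruk, and Paulsen \cite{FKP} is the numerical radius of
$x_1\otimes g_1+x_2\otimes g_2$ in $\A\omin\cstar(\ftwo)$. Extending a theorem of
Ando \cite{Ando}, they show that when $\A=\B(\hil)$ the inequality
$w(x_1,x_2)<\frac12$ is equivalent to the existence of a strictly positive matrix
\[
\left[\begin{array}{ccc} a&x_1&0\\ x_1^*&b&x_2\\ 0&x_2^*&c\end{array}\right],
\qquad a+b+c=1 .
\]
Compression by the column $(1,g_1,g_1g_2)$ turns such a matrix into an expression of
$1+\sum_j(x_j\otimes g_j+x_j^*\otimes g_j^*)$ as a sum of hermitian squares. Their
main result is that the equivalence persists in all matrix algebras over $\A$
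precisely when $\A$ has the weak expectation property (WEP). Behind it lies
Kirchberg's theorem \cite{Kir93} that WEP amounts to the equality
$\A\omin\cstar(\ftwo)=\A\omax\cstar(\ftwo)$.

In one variable the universal unitary is the bilateral shift. Ando's theorem
therefore has a second multivariable analogue, in which $g_1,g_2$ are replaced by
their images $\lambda_1,\lambda_2$ in the regular representation.

\begin{definition}
The \emph{reduced free joint numerical radius} $w_{\rm r}(x_1,x_2)$ is the numerical
radius of $x_1\otimes\lambda_1+x_2\otimes\lambda_2$ in $\A\omin\cred(\ftwo)$.
\end{definition}

We determine the C$^*$-algebras in which this second analogue holds. Below, $\odot$
is the algebraic tensor product, and QWEP means being a quotient of a C$^*$-algebra
with WEP.

\begin{theorem}\label{main}
For a unital C$^*$-algebra $\A$, the following statements are equivalent:
\begin{enumerate}
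\item $\A$ is nuclear;
\item $\A\omin\cred(\ftwo)=\A\omax\cred(\ftwo)$;
\item $\A\odot\cred(\ftwo)$ has fewer than $2^{\aleph_0}$ C$^*$-norms;
\item for all $m$ and all $x_1,x_2\in M_m(\A)$ with $w_{\rm r}(x_1,x_2)<\frac12$, the
element $1+\sum_j(x_j\otimes\lambda_j+x_j^*\otimes\lambda_j^*)$ is a sum of
hermitian squares in $M_m(\A)\odot\cred(\ftwo)$;
\item $\A\omax\cred(\ftwo)$ is exact;
\item $\A\omax\cred(\ftwo)$ is QWEP.
\end{enumerate}
\end{theorem}

Nuclearity asks for a unique C$^*$-norm on $\A\odot\B$ for every $\B$. The theorem
says that one $\B$ suffices, and that it can be taken to be the first known
non-nuclear C$^*$-algebra \cite{Tak64}, which is simple and exact. By contrast,
Kirchberg's two test algebras $\cstar(\ftwo)$ and $\B(\hil)$ do not detect
nuclearity even when used together, by an example of Pisier \cite{Pis20}. The
equivalence of (1), (2), and (3) also holds for each Brown--Guentner completion
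$\cp(\ftwo)$ with $2\le p<\infty$ (Theorem \ref{norms}). So WEP appears only at the
endpoint $p=\infty$.

Statements (5) and (6) come from a dichotomy (Theorem \ref{retract}). Either the
kernel of $\A\omax\cred(\ftwo)\to\A\omin\cred(\ftwo)$ is zero, or the identity map of
$\cstar(\ftwo)$ factors approximately through its unitisation. The negative solution
of the Connes Embedding Problem \cite{MIP} is used only for (6)$\Rightarrow$(1).

The closest earlier results are as follows. Kavruk \cite{Kav} found
finite-dimensional operator systems that detect nuclearity; we know of no earlier
exact C$^*$-algebra that does. Wiersma \cite{Wie} proved that
$\cred(\Gamma_1)\odot\cred(\Gamma_2)$ has continuum many C$^*$-norms when both groups
contain $\ftwo$. Ozawa and Pisier \cite{OP} obtained continuum many norms for pairs
of non-nuclear von Neumann algebras. For $\A=\cred(\ftwo)$, the diagonal copy of
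$\cstar(\ftwo)$ in $\A\omax\cred(\ftwo)$ appears in \cite[Chapter 8]{PisBook}. In all
of these C$^*$-algebraic results, free groups are visibly present in both factors.

The difficulty in Theorem \ref{main} is that a non-nuclear C$^*$-algebra has no
evident connection with free groups. Indeed, a non-amenable group need not contain
$\ftwo$ \cite{Ols}. Gaboriau and Lyons \cite{GL} recovered $\ftwo$ inside the
Bernoulli shift of any non-amenable group. Our Theorem \ref{inj} is a counterpart
for von Neumann algebras: every non-injective one has a correspondence with
$L(\ftwo)$ that is not weakly coarse.

Here is the idea of the proof. Non-injectivity supplies $D$ unitaries $v_i$ with
$\|\sum v_i\otimes\overline{v_i}\|\le\rho D$, where $\rho$ is as small as we please.
They define a representation of a free group, usually far from faithful. Damp it by
Haagerup's positive definite function $\theta^{|t|}$. The result is contained in a
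multiple of the regular representation once $2\rho D\theta^2<1$. Yet its correlation
with the original unitaries exceeds what the minimal norm permits once
$D\theta^2\gg1$. For small $\rho$ the two conditions are compatible.

\section{REPRESENTATIONS OF FREE GROUPS}

C$^*$-algebras other than ideals are unital, group representations are unitary, and
``ucp'' stands for unital completely positive. We use \cite{BO} for standard facts
about tensor products. Throughout, $2\le p<\infty$.

\begin{definition}
A representation $\pi$ of a group $\Gamma$ is \emph{$p$-summable} if the vectors
$\xi$ for which $t\mapsto\langle\pi(t)\xi,\xi\rangle$ lies in $\ell^p(\Gamma)$ span a
dense subspace. The completion of $\mathbb C\Gamma$ in the supremum of the norms of
all $p$-summable representations is denoted by $\cp(\Gamma)$.
\end{definition}

This is the algebra of Brown and Guentner \cite{BG}. For $\Gamma=\ftwo$, different
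values of $p$ give different completions \cite{Oka}.

The set of vectors in the definition is invariant under $\pi(\Gamma)$. Hence
$p$-summability is preserved by restriction to a subgroup and by tensoring with an
arbitrary representation. It is also preserved by induction, since inducing extends a
coefficient function by zero. By Godement's theorem \cite[13.8.6]{Dix}, a
$2$-summable representation is contained in a multiple of the regular representation
$\lambda$. It therefore extends to a normal representation of the group von Neumann
algebra $L(\Gamma)$, and $\cstar_{\ell^2}(\Gamma)=\cred(\Gamma)$.

Let $F$ be free on a finite set $S$, with word length $|\cdot|$, and let
$0\le\theta<1$. Put $\theta'=\sqrt{1-\theta^2}$. For $s\in S\cup S^{-1}$ define a
unitary $\pi_\theta(s)$ on $\ell^2(F)$ by
\[
\delta_1\mapsto\theta\delta_1+\theta'\delta_s,\qquad
\delta_{s^{-1}}\mapsto\theta'\delta_1-\theta\delta_s,\qquad
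\delta_t\mapsto\delta_{st}\quad(t\ne1,s^{-1}).
\]
One checks that $\pi_\theta(s^{-1})=\pi_\theta(s)^{-1}$. So $\pi_\theta$ is a
representation of $F$, and $\pi_0=\lambda$. It is the realisation, due to Pytlik and
Szwarc \cite{PS}, of Haagerup's positive definite function \cite{Haa79}. Let $P$ be
the projection onto $\mathbb C\delta_1$. The decomposition in part (2) below is
modelled on the one used for $\lambda$ in \cite{HP}.

\begin{lemma}\label{pitheta}
The representation $\pi_\theta$ has the following properties.
\begin{enumerate}
\item The vector $\delta_1$ is cyclic, and
$\langle\pi_\theta(t)\delta_1,\delta_1\rangle=\theta^{|t|}$.
\item For $s\in S$ one can write $\pi_\theta(s)=\theta P+b_s+c_s$, where
$\sum_sb_sb_s^*\le1$ and $\sum_sc_s^*c_s\le1$.
\item If $I\subset S$ and $k_s$, $s\in I$, are contractions on a Hilbert space, then
\[
\Bigl\|\sum_{s\in I}\pi_\theta(s)\otimes k_s-\theta P\otimes\sum_{s\in I}k_s\Bigr\|
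\le2\sqrt{|I|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a reduced word $t=s_1\cdots s_L$, induction on $L$ gives
\[
\pi_\theta(t)\delta_1=\theta^L\delta_1+\theta'\sum_{k=1}^L\theta^{L-k}\delta_{s_1\cdots s_k}.
\]
This proves (1).

For $s\in S\cup S^{-1}$, let $Q_s$ be the projection onto the span of the $\delta_t$
with $t$ beginning with $s$. These projections are mutually orthogonal. The
definition of $\pi_\theta$ shows that $(1-Q_s)\pi_\theta(s)(1-Q_{s^{-1}})=\theta P$.
Thus (2) holds with $b_s=Q_s\pi_\theta(s)$ and $c_s=(1-Q_s)\pi_\theta(s)Q_{s^{-1}}$.

Finally,
$\|\sum b_s\otimes k_s\|^2\le\|\sum b_sb_s^*\|\,\|\sum k_s^*k_s\|\le|I|$, and the
same bound holds for $\sum c_s\otimes k_s$. This gives (3).
\end{proof}

The next lemma bounds minimal tensor norms. Its proof uses the spectral radius
argument of \cite{CHH}; compare \cite{Oka}.

\begin{lemma}\label{minbound}
Suppose that $s_1,\dots,s_D$ freely generate a subgroup $F$ of $\ftwo$, and that
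$a_1,\dots,a_D\in\A$ are contractions. Then $\sum_ia_i\otimes s_i$ has norm at most
$2D^{1-1/p}$ in $\A\omin\cp(\ftwo)$.
\end{lemma}

\begin{proof}
Represent $\A$ faithfully and dilate the $a_i$ to unitaries. These define a
representation of $F$. Its tensor product with a $p$-summable representation of
$\ftwo$ is a $p$-summable representation of $F$. So it is enough to prove that
$\|\pi(f)\|\le C:=2D^{1-1/p}$, where $f=\sum_is_i$ and $\pi$ is any $p$-summable
representation of $F$.

Convolution by $f$ or by $f^*$ has norm $D$ on $\ell^1(F)$. By Lemma
\ref{pitheta}(3) with $\theta=0$, it has norm at most $2\sqrt D$ on $\ell^2(F)$. By
interpolation its norm on $\ell^q(F)$, where $1/p+1/q=1$, is at most
$D^{1-2/p}(2\sqrt D)^{2/p}\le C$. If $\xi$ has coefficient function
$\varphi\in\ell^p(F)$, then for all $m$
\[
\langle\pi(f^*f)^m\xi,\xi\rangle\le\|(f^*f)^m\|_q\,\|\varphi\|_p\le C^{2m}\|\varphi\|_p .
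\]
Hence $\xi$ lies in the spectral subspace of $\pi(f^*f)$ for $[0,C^2]$. Such vectors
span a dense subspace, so $\|\pi(f)\|\le C$.
\end{proof}

The last lemma of this section controls the damped representations. It replaces the
count of relations in Kesten's criterion \cite{Kes} by a sum of squares of
coefficients.

\begin{lemma}\label{damp}
Let $v$ be a representation of $F$ on $\hilk$, and let
$R=\|\sum_{s\in S}v(s)\otimes\overline{v(s)}\|$. If $2R\theta^p<1$, then
$\pi_\theta\otimes v$ is $p$-summable.
\end{lemma}

\begin{proof}
Put $X=\sum_{s\in S\cup S^{-1}}v(s)\otimes\overline{v(s)}$, so that $\|X\|\le2R$. Let
$\kappa\in\hilk$ be a unit vector. Then
$\langle X^L(\kappa\otimes\bar\kappa),\kappa\otimes\bar\kappa\rangle$ is the sum of
$|\langle v(t)\kappa,\kappa\rangle|^2$ over all words $t$ of length $L$, reduced or
not. Discarding the non-reduced words and using $p\ge2$, we obtain
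\[
\sum_{t\in F}\bigl|\theta^{|t|}\langle v(t)\kappa,\kappa\rangle\bigr|^p
\le\sum_{L\ge0}\theta^{pL}\sum_{|t|=L}|\langle v(t)\kappa,\kappa\rangle|^2
\le\sum_{L\ge0}(2R\theta^p)^L<\infty .
\]
So $\delta_1\otimes\kappa$ has a $p$-summable coefficient function. Since $\delta_1$
is cyclic and $\kappa$ is arbitrary, the translates
$\pi_\theta(t)\delta_1\otimes v(t)\kappa$ span a dense subspace.
\end{proof}

\section{COMMUTING REPRESENTATIONS FROM NON-INJECTIVITY}

We use the following form, due to Haagerup \cite[Lemma 2.2]{Haa85}, of a criterion of
Connes \cite{Con}. \emph{A von Neumann algebra is finite and injective if and only if
$\|\sum_{i=1}^Dzu_i\otimes\overline{zu_i}\|=D$ for every nonzero central projection
$z$ and all unitaries $u_1,\dots,u_D$.} The next lemma adapts this criterion to
algebras of arbitrary type.

\begin{lemma}\label{gap}
Let $\M$ be a non-injective von Neumann algebra and let $\rho>0$. There exist a
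nonzero projection $e\in\M$, an integer $D\ge1/\rho$, and unitaries $u_1,\dots,u_D$
of $e\M e$ such that:
\begin{enumerate}
\item $\|\sum_iu_i\otimes\overline{u_i}\|\le\rho D$;
\item some state $\omega$ of $e\M e$ satisfies $\omega(u_i^*xu_i)=\omega(x)$ for all
$x$ and $i$;
\item there are a normal representation of $\M$ on a Hilbert space $\hilk$ and
unitaries $v_1,\dots,v_D$ in its commutant, with
$\|\sum_iv_i\otimes\overline{v_i}\|\le\rho D$, such that for every $\eps>0$ some
unit vector $\xi\in\hilk$ satisfies $\|u_iv_i\xi-\xi\|<\eps$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a projection $e$ and a conditional expectation $E$, not necessarily
normal, of $e\M e$ onto a finite non-injective von Neumann subalgebra $\N$. If the
finite summand of $\M$ is not injective, take $\N=e\M e$ to be that summand.

Otherwise we may assume that $\M$ is properly infinite, so that
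$\M\cong\M\bar\otimes\B(L^2(\mathbb R))$. Let $\tilde\M$ be the crossed product of
$\M$ by a modular automorphism group. It is semifinite, and it is the fixed point
algebra of an action of $\mathbb R$ on $\M\bar\otimes\B(L^2(\mathbb R))$. Moreover,
$\M$ is the fixed point algebra of the dual action on $\tilde\M$
\cite[Chapters X and XII]{Tak}. Averaging with an invariant mean on $\mathbb R$ gives
conditional expectations
\[
\M\bar\otimes\B(L^2(\mathbb R))\to\tilde\M
\qquad\text{and}\qquad\tilde\M\to\M .
\]
By the second, $\tilde\M$ is not injective. Its finite projections increase to $1$.
If all of its finite corners were injective, a point-weak$^*$ limit of projections
onto them would show that $\tilde\M$ is injective. So $\N=e\tilde\M e$ is
non-injective for some finite projection $e$, and the first expectation restricts to
the required $E$.

Apply Haagerup's criterion to $\N$. After replacing $e$ by a nonzero central
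projection of $\N$, we obtain unitaries $u_1,\dots,u_d\in\N$, $d\ge2$, with
$\|\sum u_i\otimes\overline{u_i}\|=cd$ and $c<1$. The $D=d^m$ products of length $m$
satisfy the same estimate with $c^m$ in place of $c$. Taking $m$ large gives (1) and
$D\ge1/\rho$. For (2), compose $E$ with a tracial state of $\N$.

For (3), let $\M$ act in standard form on $\hil$, with modular conjugation $J$. Put
$\hilk=JeJ\hil$, and let $v_i$ be the restriction of $Ju_iJ$ to $\hilk$. These are
unitaries commuting with $\M$, and the norm estimate follows from (1).

The normal states of $e\M e$ form a convex set that is weak$^*$ dense in the state
space. By (2) and the Hahn--Banach theorem, one of them, say $\omega'$, satisfies
$\|\omega'(u_i^*\cdot u_i)-\omega'\|<\eps^2$ for all $i$. Regard $\omega'$ as a state
of $\M$ supported under $e$, and let $\xi$ be the vector of the positive cone that
represents it. Then $\xi\in\hilk$. The vector $u_iJu_iJ\xi$ lies in the positive cone
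and represents $\omega'(u_i^*\cdot u_i)$. The Powers--St{\o}rmer inequality
\cite[Chapter IX]{Tak} now gives $\|u_iv_i\xi-\xi\|<\eps$.
\end{proof}

We now come to the main construction. It produces elements that are negligible in the
minimal norm, but that can imitate any prescribed unitaries in a commuting
representation.

\begin{theorem}\label{core}
Let $\A$ be a weak$^*$ dense unital C$^*$-subalgebra of a non-injective von Neumann
algebra $\M$. Let $n\in\mathbb N$ and $0<\eps<1$. There exist elements
$y_1,\dots,y_n\in\A\odot\mathbb C\ftwo$, a contraction $T$ on a Hilbert space
$\hill$, and a unit vector $\zeta\in\hill$ such that:
\begin{enumerate}
\item $\|T\zeta-\zeta\|\le\eps$, and each $y_j$ has norm at most $\eps$ in
$\A\omin\cp(\ftwo)$;
\item for every $n$-tuple $V=(V_1,\dots,V_n)$ of unitaries on a Hilbert space
$\hil_V$, there is a representation $\Pi_V$ of $\A\omax\cp(\ftwo)$ on
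$\hil_V\otimes\hill$ with
\[
\|\Pi_V(y_j)-V_j\otimes T\|\le\eps\qquad(1\le j\le n);
\]
\item the compression of $\Pi_V$ to $\hil_V\otimes\mathbb C\zeta\cong\hil_V$ takes
values in $\cstar(V_1,\dots,V_n)$;
\item $\Pi_V$ is the product of a normal representation of $\M$ and a $p$-summable
representation of $\ftwo$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\rho>0$ with $2(4n\rho)^{1/p}\le\eps$, and apply Lemma \ref{gap}. By the
Kaplansky density theorem, there are contractions $a_1,\dots,a_D\in\A$ and a unit
vector $\xi\in\hilk$ with $\|a_iv_i\xi-\xi\|<\eps$ for all $i$. Put
$\theta=(4n\rho D)^{-1/p}$. Then $\theta<1$ because $\rho D\ge1$, and
\begin{equation}\label{window}
\frac2{\theta\sqrt D}\le\frac2{\theta D^{1/p}}=2(4n\rho)^{1/p}\le\eps .
\tag{3.2.1}
\end{equation}

The group $\ftwo$ has malnormal free subgroups of every finite rank; generic tuples
of long words generate such subgroups \cite{Jit}. Choose one, $F$, with a basis
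$\{s_{ji}:1\le j\le n,\ 1\le i\le D\}$. Malnormality means that
$F\cap tFt^{-1}=\{1\}$ for $t\notin F$. Define
\[
y_j=\frac1{\theta D}\sum_{i=1}^Da_i\otimes s_{ji}.
\]
By Lemma \ref{minbound} and \eqref{window}, the minimal norm of $y_j$ is at most
$\eps$.

Given $V$, define representations $\sigma$ and $v$ of $F$ by $\sigma(s_{ji})=V_j$ and
$v(s_{ji})=v_i$. The constant $R$ of Lemma \ref{damp} for $v$ is at most $n\rho D$,
so $2R\theta^p\le\frac12$. Hence $\pi_\theta\otimes v$ is $p$-summable, and so is
$\sigma\otimes\pi_\theta\otimes v$. Induce the latter representation to $\ftwo$. The
result is a $p$-summable representation on $\hil_V\otimes\hill$, where
\[
\hill=\ell^2(\ftwo/F)\otimes\ell^2(F)\otimes\hilk .
\]
It commutes with the normal action of $\M$ on the factor $\hilk$. Let $\Pi_V$ be the
product of the two actions. Then (4) holds.

Let $P_F$ be the projection of $\ell^2(\ftwo/F)$ onto $\mathbb C\delta_F$, and put
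\[
T=P_F\otimes P\otimes\frac1D\sum_{i=1}^Da_iv_i,\qquad
\zeta=\delta_F\otimes\delta_1\otimes\xi .
\]
Then $T$ is a contraction and $\|T\zeta-\zeta\|\le\eps$. This completes (1).

The summand belonging to the trivial coset reduces both $\Pi_V(y_j)$ and
$V_j\otimes T$. On it,
\[
\Pi_V(y_j)=V_j\otimes\frac1{\theta D}\sum_{i=1}^D\pi_\theta(s_{ji})\otimes a_iv_i .
\]
By Lemma \ref{pitheta}(3), this differs from $V_j\otimes T$ by at most
$2/(\theta\sqrt D)\le\eps$.

On the orthogonal complement, $V_j\otimes T$ vanishes. By malnormality, $F$ permutes
the nontrivial cosets freely. The complement can therefore be written as
$\ell^2(F)\otimes\hill'$, with $F$ acting as $\lambda\otimes1$ and $\A$ acting on
$\hill'$. Lemma \ref{pitheta}(3), applied to $\pi_0=\lambda$, bounds the norm of
$\Pi_V(y_j)$ there by $2/(\theta\sqrt D)\le\eps$. This proves (2).

Finally, the compression in (3) sends $a\otimes t$ to $0$ if $t\notin F$, and to
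$\theta^{|t|}\langle av(t)\xi,\xi\rangle\,\sigma(t)$ if $t\in F$. Here $|t|$ is the
length in $F$. All of these values lie in $\cstar(V_1,\dots,V_n)$.
\end{proof}

\section{NUCLEARITY OF C$^*$-ALGEBRAS}

A C$^*$-algebra $\A$ is nuclear if and only if $\A^{**}$ is injective \cite{CE}. So
Theorem \ref{core} applies, with $\M=\A^{**}$, to every non-nuclear $\A$. To count
norms we combine it with a device based on property (T), as in \cite{JP,OP}.

\begin{theorem}\label{norms}
For fixed $2\le p<\infty$, the following statements are equivalent for a
C$^*$-algebra $\A$:
\begin{enumerate}
\item $\A$ is nuclear;
\item $\A\omin\cp(\ftwo)=\A\omax\cp(\ftwo)$;
\item $\A\odot\cp(\ftwo)$ has fewer than $2^{\aleph_0}$ C$^*$-norms.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate. Assume that $\A$
is not nuclear.

Let $t_1=1,t_2,\dots,t_n$ generate ${\rm SL}_3(\mathbb Z)$. By property (T) and
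uniform convexity, there is $c<1$ such that $\|\frac1n\sum_j\pi(t_j)\|\le c$ for
every representation $\pi$ without nonzero invariant vectors. The group is infinite
and residually finite, so it has a sequence $(\sigma_k)$ of pairwise inequivalent
finite-dimensional irreducible representations. By Schur's lemma, the norm of
$\frac1n\sum_j\overline{\sigma_k(t_j)}\otimes\sigma_l(t_j)$ is $1$ if $k=l$ and is at
most $c$ otherwise.

Apply Theorem \ref{core} with $\eps<(1-c)/3$. Let $\Pi_l$ be the representation
attached to the tuple $(\sigma_l(t_j))_j$, and consider the matrices
\[
z_k=\frac1n\sum_{j=1}^n\overline{\sigma_k(t_j)}\otimes y_j
\]
over $\A\odot\cp(\ftwo)$. Since $\|T\|\ge1-\eps$, we have
\[
\|z_k\|_{\min}\le\eps,\qquad
\|\Pi_l(z_k)\|\le c+\eps\quad(l\ne k),\qquad
\|\Pi_k(z_k)\|\ge1-2\eps>c+\eps .
\]
For $I\subset\mathbb N$, the formula
$\|x\|_I=\max\{\|x\|_{\min},\sup_{l\in I}\|\Pi_l(x)\|\}$ defines a C$^*$-norm. A
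C$^*$-norm determines the norms of matrices, and $\|z_k\|_I>c+\eps$ exactly when
$k\in I$. Hence these norms are pairwise distinct.
\end{proof}

The next theorem describes how large the difference between the two tensor products
must be.

\begin{theorem}\label{retract}
Let $\A$ be non-nuclear, and let $\J$ be the kernel of the quotient map
$\A\omax\cp(\ftwo)\to\A\omin\cp(\ftwo)$. For every $n$ there are sequences of ucp maps
\[
\alpha_k:\cstar(\fn)\to\J+\mathbb C1,\qquad
\beta_k:\A\omax\cp(\ftwo)\to\cstar(\fn)
\]
such that $\|\beta_k(\alpha_k(x))-x\|\to0$ for all $x\in\cstar(\fn)$.
\end{theorem}

\begin{proof}
Represent $\cstar(\fn)$ faithfully, and let $V_1,\dots,V_n$ be its generators. Apply
Theorem \ref{core} with a given $\eps$. Write $\Pi=\Pi_V$, and let $\beta$ be the
compression in part (3) of that theorem.

The distance from $y_j$ to $\J$ is $\|y_j\|_{\min}\le\eps$. So there is $y_j'\in\J$
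with $\|\Pi(y_j')-V_j\otimes T\|\le3\eps$, and in particular
$\|\Pi(y_j')\|\le1+3\eps$. Contractions in $\Pi(\J)$ lift to contractions in $\J$.
Hence there is a contraction $z_j\in\J$ with $\Pi(z_j)=\Pi(y_j')/(1+3\eps)$. It
satisfies $\|\Pi(z_j)-V_j\otimes T\|\le6\eps$, and so $\|\beta(z_j)-V_j\|\le7\eps$.

The unitaries
\[
\left[\begin{array}{cc} z_j&(1-z_jz_j^*)^{1/2}\\ (1-z_j^*z_j)^{1/2}&-z_j^*\end{array}\right]
\]
define a homomorphism $\cstar(\fn)\to M_2(\J+\mathbb C1)$. Its upper left corner is a
ucp map $\alpha$ with $\alpha(V_j)=z_j$.

Taking $\eps=1/(k+1)$, we obtain maps with $\beta_k\alpha_k(V_j)\to V_j$ for each
$j$. The sequence $(\beta_k\alpha_k)$ defines a ucp map of $\cstar(\fn)$ into
$\ell^\infty(\cstar(\fn))/c_0(\cstar(\fn))$. This map agrees with the diagonal
embedding on the unitary generators, which therefore lie in its multiplicative
domain. So it equals the diagonal embedding.
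\end{proof}

\begin{corollary}\label{exact}
The C$^*$-algebra $\A\omax\cred(\ftwo)$ is exact if and only if $\A$ is nuclear.
\end{corollary}

\begin{proof}
If $\A$ is nuclear, this algebra is a minimal tensor product of exact algebras.
Conversely, suppose that it is exact and that $\A$ is not nuclear. Every ucp map from
an exact C$^*$-algebra into $\B(\hil)$ is nuclear. By Theorem \ref{retract}, a
faithful representation of $\cstar(\ftwo)$ is then a point-norm limit of nuclear
maps. This contradicts Wassermann's theorem \cite{Was} that $\cstar(\ftwo)$ is not
exact.
\end{proof}

We record two special cases of Theorem \ref{norms}. A group representation is
\emph{tempered} if it is weakly contained in the regular representation.

\begin{corollary}
\begin{enumerate}
\item A simple C$^*$-algebra $\A$ is nuclear if and only if $\A\omax\cred(\ftwo)$ is
simple.
\item A discrete group $G$ is amenable if and only if every representation of
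$G\times\ftwo$ that is tempered on both factors is tempered.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), $\cred(\ftwo)$ is simple \cite{Pow}, and a minimal tensor product of simple
C$^*$-algebras is simple \cite{Tak64}. So the maximal tensor product is simple
exactly when it equals the minimal one. For (2), the stated condition says that
$\cred(G)\omax\cred(\ftwo)=\cred(G\times\ftwo)$, and $\cred(G)$ is nuclear exactly
when $G$ is amenable \cite{Lan}.
\end{proof}

\section{THE REDUCED FORM OF ANDO'S THEOREM}

For $x_1,x_2\in M_m(\A)$, put
\[
h(x_1,x_2)=1+\sum_{j=1}^2(x_j\otimes\lambda_j+x_j^*\otimes\lambda_j^*).
\]
For each $z\in\mathbb T$ there is an automorphism of $\cred(\ftwo)$ sending
$\lambda_j$ to $z\lambda_j$. The numerical range of $\sum_jx_j\otimes\lambda_j$ is
therefore invariant under rotation. Consequently $w_{\rm r}(x_1,x_2)<\frac12$ if and
only if $h(x_1,x_2)$ is strictly positive, meaning positive and invertible, in the
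minimal tensor product.

\begin{theorem}\label{ando}
The following statements are equivalent for a C$^*$-algebra $\A$:
\begin{enumerate}
\item $\A$ is nuclear;
\item for all $m$ and all $x_1,x_2\in M_m(\A)$ with $w_{\rm r}(x_1,x_2)<\frac12$, the
element $h(x_1,x_2)$ is a finite sum $\sum_kz_k^*z_k$ with
$z_k\in M_m(\A)\odot\cred(\ftwo)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). By nuclearity, $h=h(x_1,x_2)$ is strictly positive in the
maximal tensor product. The sums of hermitian squares in $M_m(\A)\odot\cred(\ftwo)$
form a convex cone. It has $1$ as an order unit, because for self-adjoint
contractions $a$ and $b$
\[
2(1+a\otimes b)=(1+a)\otimes(1+b)+(1-a)\otimes(1-b).
\]
If $h$ were outside this cone, some unital linear functional would be nonnegative on
the cone and nonpositive at $h$. By the GNS construction it would extend to a state
of the maximal tensor product, which is impossible.

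(2)$\Rightarrow$(1). We follow the proofs of \cite[Theorems 3.3 and 4.3]{FKP}. Let
$\mathcal S$ be the operator system spanned by $1$ and the $\lambda_j^{\pm1}$. A
strictly positive element of $M_m(\A)\omin\mathcal S$ has the form
\[
x_0\otimes1+\sum_j(x_j\otimes\lambda_j+x_j^*\otimes\lambda_j^*).
\]
Applying the canonical trace to the second factor shows that $x_0$ is strictly
positive. After conjugation by $x_0^{-1/2}\otimes1$, statement (2) applies and shows
that the element is positive in the maximal tensor product. Thus the identity map
$\A\omin\mathcal S\to\A\omax\cred(\ftwo)$ is ucp.

Represent the target faithfully on $\hil$, and extend this map to a ucp map
$\A\omin\cred(\ftwo)\to\B(\hil)$. The multiplicative domain of the extension contains
$\A\otimes1$ and the unitaries $1\otimes\lambda_j$. So the extension is a
homomorphism, and the minimal and maximal norms agree. By Theorem \ref{norms}, $\A$
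is nuclear.
\end{proof}

In particular, the reduced form of Ando's theorem fails in $\B(\ell^2)$, where the
full form of \cite{FKP} holds.

\section{INJECTIVE VON NEUMANN ALGEBRAS}

By a \emph{correspondence} between two von Neumann algebras we mean a pair of
commuting normal representations. It is \emph{weakly coarse} if the product
representation is continuous for the minimal tensor norm.

\begin{theorem}\label{inj}
The following statements are equivalent for a von Neumann algebra $\M$:
\begin{enumerate}
\item $\M$ is injective;
\item every correspondence between $\M$ and $L(\ftwo)$ is weakly coarse;
\item every normal ucp map $L(\ftwo)\to\M$ extends to a ucp map
$\B(\ell^2(\ftwo))\to\M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) implies (3) by definition. It implies (2) because injective von Neumann
algebras are semidiscrete \cite{Con,EL,BO}. Assume from now on that $\M$ is not
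injective.

Apply Theorem \ref{core} with $\A=\M$, $p=2$, $n=1$, $V_1=1$, and $\eps=\frac14$. By
part (4) and Godement's theorem, $\Pi_V$ comes from a correspondence between $\M$ and
$L(\ftwo)$. Since $\|\Pi_V(y_1)\|\ge\frac12$ and $\|y_1\|_{\min}\le\frac14$,
statement (2) fails.

To see that (3) fails, apply Lemma \ref{gap} with $\rho<\frac1{16}$, and put
$\theta=(4\rho D)^{-1/2}$. Then $\theta\sqrt D>2$. Let $F\subset\ftwo$ be free on
$s_1,\dots,s_D$, and let $u$ be the representation of $F$ in $e\M e$ with
$u(s_i)=u_i$. By Lemma \ref{damp}, $\pi_\theta\otimes u$ extends normally to $L(F)$.
Compressing by $\delta_1$ gives a normal ucp map $L(F)\to e\M e$ that sends
$\lambda(t)$ to $\theta^{|t|}u(t)$. Compose it with the canonical expectation
$L(\ftwo)\to L(F)$, and add ${\rm tr}(\cdot)(1-e)$. We obtain a normal ucp map
$\varphi:L(\ftwo)\to\M$ with $\varphi(\lambda(s_i))=\theta u_i$.

Suppose that $\varphi$ has a ucp extension $\tilde\varphi$, and put
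$\psi=e\tilde\varphi(\cdot)e$. As a representation of $F$, the space $\ell^2(\ftwo)$
is a multiple of $\ell^2(F)$. So Lemma \ref{pitheta}(2) gives
$\lambda(s_i)=b_i+c_i$ with $\sum b_ib_i^*\le1$ and $\sum c_i^*c_i\le1$. The state
$\omega$ of Lemma \ref{gap} satisfies $\omega(xu_i^*)=\omega(u_i^*x)$. By the
Cauchy--Schwarz and Kadison--Schwarz inequalities,
\begin{align*}
\theta D&=\sum_i\omega(\psi(b_i)u_i^*)+\sum_i\omega(u_i^*\psi(c_i))\\
&\le\sum_i\omega(\psi(b_ib_i^*))^{1/2}+\sum_i\omega(\psi(c_i^*c_i))^{1/2}\le2\sqrt D .
\end{align*}
This contradicts $\theta\sqrt D>2$.
\end{proof}

Theorem \ref{inj} supplies many further algebras that detect nuclearity.

\begin{corollary}\label{more}
Suppose that $\B$ satisfies one of the following conditions:
\begin{enumerate}
\item $\B=\cred(\Gamma)$ for a group $\Gamma$ containing $\ftwo$;
\item $\B$ is locally reflexive (for instance, exact), and in some representation its
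weak closure admits a normal conditional expectation onto a copy of $L(\ftwo)$.
\end{enumerate}
Then $\A\omin\B=\A\omax\B$ only if $\A$ is nuclear.
\end{corollary}

\begin{proof}
In case (1), the expectation of $\cred(\Gamma)$ onto $\cred(\ftwo)$ shows that
$\A\omax\cred(\ftwo)$ embeds in $\A\omax\cred(\Gamma)$. Theorem \ref{norms} applies.

In case (2), there are a possibly non-unital copy of $L(\ftwo)$ in $\B^{**}$ and a
normal ucp map $E:\B^{**}\to L(\ftwo)$ that fixes it. Suppose that $\A$ is not
nuclear. Theorem \ref{core} with $p=2$ gives a representation $\pi$ of $\A$ and a
commuting normal representation $\varrho$ of $L(\ftwo)$ whose product is not
continuous for the minimal norm.

The map $a\otimes b\mapsto\pi(a)\varrho(E(b))$ is ucp on $\A\omax\B$. If
$\A\omax\B=\A\omin\B$, it extends normally to $(\A\omin\B)^{**}$. By normality, the
same formula then holds for $b\in\B^{**}$. Local reflexivity says that the canonical
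map $\A\odot\B^{**}\to(\A\omin\B)^{**}$ is continuous for the minimal norm
\cite[\S9.2]{BO}. Restricting to $\A\odot L(\ftwo)$ gives a contradiction.
\end{proof}

For example, (2) applies to $\cred(\mathbb Z\wr G)$ for every countable exact
non-amenable group $G$, since $L(\mathbb Z\wr G)$ contains $L(\ftwo)$ \cite{GL}.

\section{THE CONNES EMBEDDING PROBLEM}

Kirchberg \cite{Kir93} proved that the Connes Embedding Problem, the QWEP conjecture,
and the equality
\[
\cstar(\ftwo)\omin\cstar(\ftwo)=\cstar(\ftwo)\omax\cstar(\ftwo)
\]
are equivalent. In \cite{FKP} the problem is recast as a $3\times3$ completion
problem. It was answered negatively in \cite{MIP}, and another disproof has recently
been given in \cite{ALT}. We show that the failure can be witnessed using any
non-nuclear C$^*$-algebra.

\begin{theorem}\label{qwep}
The C$^*$-algebra $\A\omax\cred(\ftwo)$ is QWEP if and only if $\A$ is nuclear.
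\end{theorem}

\begin{proof}
The algebra $\cred(\ftwo)$ is QWEP, and QWEP is preserved by tensoring with a nuclear
C$^*$-algebra \cite{Oz}. This proves one direction.

Conversely, suppose that $\A$ is not nuclear and that $\A\omax\cred(\ftwo)$ is a
quotient of a unital C$^*$-algebra $\mathcal W$ with WEP. Take $\alpha_k,\beta_k$ from
Theorem \ref{retract} with $n=p=2$. Since $\cstar(\ftwo)$ has the lifting property
\cite[Theorem 13.1.3]{BO}, each $\alpha_k$ lifts to a ucp map
$\tilde\alpha_k:\cstar(\ftwo)\to\mathcal W$. By Kirchberg's theorem, the minimal and
maximal norms agree on $\mathcal W\odot\cstar(\ftwo)$. Hence, for
$x\in\cstar(\ftwo)\odot\cstar(\ftwo)$,
\[
\|(\beta_k\alpha_k\otimes{\rm id})x\|_{\max}
\le\|(\tilde\alpha_k\otimes{\rm id})x\|_{\max}
=\|(\tilde\alpha_k\otimes{\rm id})x\|_{\min}\le\|x\|_{\min}.
\]
Letting $k\to\infty$ gives $\|x\|_{\max}=\|x\|_{\min}$, contrary to \cite{MIP}.
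\end{proof}

Theorem \ref{main} now follows from Theorems \ref{norms}, \ref{ando}, and \ref{qwep}
together with Corollary \ref{exact}.

Two related questions are not settled here. The first is whether any two
non-injective von Neumann algebras admit a correspondence that is not weakly coarse;
our construction needs a free group on one side. The second is whether the full
C$^*$-algebra of a non-amenable group can have WEP.

\end{document}
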